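\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{DF}[theorem]{Defect Formula}
\newtheorem{BC}[theorem]{Base Change Theorem}
\newtheorem{VT}[theorem]{Vanishing Theorem}
\newtheorem{SL}[theorem]{Stable Limit Theorem}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{Q.E.D.}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\title[Stable limits in every characteristic]{Stable limits of semistable families of surfaces in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical model of a semistable family of surfaces of general type is a stable family, for every residue characteristic. We also classify the singularities of semistable minimal models in residue characteristics 2 and 3.
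\end{abstract}

\maketitle

\section{Introduction}

In characteristic 0, the limit of a family of surfaces of general type is found by taking a semistable model, then a minimal model, and finally the canonical model $Z$ (cf.\ [KSB]). Two properties make $Z$ a family in the moduli stack of stable surfaces. Its closed fiber satisfies the condition $(S_2)$, and the reflexive powers $\omega_Z^{[m]}$ commute with restriction to that fiber (\emph{Koll\'ar's condition}). Both come from vanishing theorems of Kodaira type, and in characteristic $p$ the first one fails for families of 3-folds [Ko3].

For families of surfaces, Arvidsson, Bernasconi and Patakfalvi [ABP] proved that stable limits exist when $p>5$, given a locally stable model. Their method rests on a vanishing theorem for log del Pezzo surfaces [ABL] which is false for $p=2,3,5$. For these primes even a terminal 3-fold need not be Cohen--Macaulay [To]. Our main result, the Stable Limit Theorem (Theorem 5.1), says that the canonical model of a semistable family of surfaces has both properties in every equal or mixed characteristic.

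Along the way we answer two questions of Kawamata. His construction of semistable minimal models [K1] carries the extra hypothesis that all the $\omega^{[m]}$ are Cohen--Macaulay, and he asked whether it is automatic. This is known for $p>5$ by [BK]. His classification of the singularities of these models is valid for $p\ne2,3$, and the correction [K2] leaves the remaining cases open. Takamatsu and Yoshikawa [TY] later constructed the minimal models for all $p$ by a method which avoids the classification. We show that the hypothesis is automatic and that the classification holds for all $p$ (Theorem 3.2).

The proof has two parts. In \S1 we compute the failure of Koll\'ar's condition in a smoothing from the closed fiber alone (Theorem 1.4). The answer has to be a nonnegative integer. For $m=2$ this leaves so few singularities that we obtain the Base Change Theorem (Theorem 2.2): every $\Q$-Gorenstein smoothing of a semi log canonical surface satisfies Koll\'ar's condition. The classification follows in \S3. The device of comparing Euler characteristics on a compactification is taken from Koll\'ar [Ko2]. Numerical obstructions to smoothing go back to [LW] and [KSB], and the same defects are studied over $\mathbb C$ in [PS].

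The condition $(S_2)$ is treated in \S4. After a base change and a subdivision in the manner of Knudsen and Mumford [KKMS], the dual complex of the minimal model carries a convex function. We filter the structure sheaf and the dualizing sheaf of the closed fiber according to the values of this function. Each graded piece lives on one component and involves only its double curves. For such sheaves the Kawamata--Viehweg vanishing turns out to be true in all characteristics (Theorem 4.4).

We do not prove semistable reduction. As in [K1], a semistable model is part of the hypothesis. We also use [TY] for the existence of minimal models, and, unlike [ABP], we treat only limits of surfaces with canonical singularities.

Until \S5, $A$ is a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field $k$. Canonical divisors are relative to $A$, and the terminology is that of [Ko1]. We use the following facts about surfaces over $k$, all valid in every characteristic.

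\begin{itemize}
\item[(V)] Let $(E,\Delta)$ be a klt surface, $h:E\to W$ a projective morphism with $\dim h(E)\ge1$, and $L$ a Weil divisor such that $L-(K_E+\Delta)$ is $h$-nef and $h$-big. Then $R^ih_*\cO_E(L)=0$ for $i>0$ [T2, Theorem 3.3].
\item[(M)] The minimal model program holds for dlt surfaces [T2]. If $(E,\Delta)$ is projective and klt and $-(K_E+\Delta)$ is ample, then $H^1(E,\cO_E)=0$ [K1, Lemma 2.2].
\item[(C)] The dual graphs of log canonical surface singularities with reduced boundary are the same as in characteristic 0 [Ko1, \S3.3].
\item[(T)] Suppose that the exceptional locus of the minimal resolution is a chain of smooth rational curves. Then the singularity is formally toric, and a curve crossing one end of the chain transversally may be taken to be invariant (cf.\ [LN, Theorem 2.6]).
\end{itemize}

We recall the reason for (T). Complete the chain by transversal curves $E_0,E_{n+1}$, and let $v_0,\dots,v_{n+1}$ be the rays of the toric resolution with the same graph. For a character $m$, the divisor $\sum\langle m,v_i\rangle E_i$ is numerically trivial, hence principal, the singularity being rational. This gives a morphism to the toric resolution which is a formal isomorphism along the chain.

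\section{Defect formula}

\begin{assumption}
In \S\S1--2, $Z$ is a normal integral scheme, flat and of finite type over $A$ of relative dimension 2, such that
\begin{enumerate}
\item $K_Z$ is $\Q$-Cartier,
\item the generic fiber is Gorenstein,
\item the closed fiber $S$ is semi log canonical.
\end{enumerate}
Thus $S$ is reduced, satisfies $(S_2)$ and has at most nodes in codimension 1. If $\nu:T\to S$ is the normalization and $C\subset S$, $D\subset T$ are the conductor curves, then $(T,D)$ is log canonical. In characteristic 2 the double cover $D\to C$ may be inseparable.
\end{assumption}

The scheme $Z$ is Cohen--Macaulay, and Gorenstein outside finitely many closed points of $S$. We fix a closed point $P\in S$ and shrink $Z$ so that it is affine and $Z\setminus\{P\}$ is Gorenstein. The natural map $\omega_Z^{[m]}|_S\to\omega_S^{[m]}$ is injective. We call the length $c(m)$ of its cokernel the \emph{defect}. It vanishes if and only if $\omega_Z^{[m]}$ is Cohen--Macaulay. The function $c$ is periodic by (1), and
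\[
c(m)\in\Z_{\ge0},\qquad c(0)=c(1)=0.
\]

\begin{lemma}
There are a proper $k$-scheme $\bar S$ containing $S$ as an open subscheme and an invertible sheaf $L$ on $\bar S\setminus\{P\}$ extending $\omega_{S\setminus\{P\}}$ with the following property. If $\cF_m$ is obtained by gluing $L^m$ and $\omega_S^{[m]}$, then $\chi(\cF_m)-c(m)$ is a polynomial in $m$.
\end{lemma}

\begin{proof}
Take an integral projective closure of $Z$ over $A$ and extend $\omega_Z$ to a torsion free sheaf on it. On the complement of $P$, blow up so that this sheaf becomes invertible modulo torsion. Nothing happens over $Z\setminus\{P\}$. So we obtain a proper flat $A$-scheme $W\supset Z$ and an invertible sheaf $L$ on $W\setminus\{P\}$ which extends $\omega_{Z\setminus\{P\}}$.

Let $\bar S$ be the closed fiber of $W$. The sheaf glued from $L^m$ and $\omega_Z^{[m]}$ is flat over $A$. Its Euler characteristic is $\chi(\cF_m)-c(m)$ on the closed fiber, and it is the polynomial $\chi(W_\eta,L^m)$ on the generic fiber.
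\end{proof}

Let $\theta$ generate $\omega_S$ at the generic points of $C$, and let $\rho$ be its residue, a rational 1-form on the normalization $D^\nu$. By $(S_2)$ and the structure of a node, we have the following description.
\begin{itemize}
\item[$(*)$] A section of $\nu_*\cO_T(m(K_T+D))$ belongs to $\omega_S^{[m]}$ if and only if its residue is $u\rho^m$ for a rational function $u$ on $C$.
\end{itemize}
If two points of $D^\nu$ lie over one point of $C^\nu$, the germs of $\rho$ at them differ by a sign. Since $K_S$ is $\Q$-Cartier, the different then has the same coefficient at both points.

\begin{lemma}
One of the following holds at $P$.
\begin{itemize}
\item[(a)] $2K_S$ is Cartier.
\item[(b)] $S$ is klt, and is neither smooth nor a rational double point.
\item[(c)] $S$ is normal, and the dual graph of its minimal resolution consists of a central curve and three chains whose determinants $(r_1,r_2,r_3)$ are $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
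\item[(d)] $C$ has one branch at $P$, and $(T,D)$ is plt over $P$. There is either one point of $T$ over $P$ (case \textup{(d1)}), or there are two (case \textup{(d2)}).
\end{itemize}
\end{lemma}

\begin{proof}
For normal $S$ this follows from (C). Indeed, simple elliptic singularities and cusps are Gorenstein, and the other singularities not listed in (b) or (c) are rational with discrepancies in $\frac12\Z$.

Let $S$ be non-normal at $P$. By $(S_2)$, its formal branches are connected through branches of $C$. The different has coefficient less than 1 at a plt point of $(T,D)$, and coefficient 1 on every branch of $D$ through any other point. Hence either all the points over $P$ are plt or none is. In the first case $D$ has one branch at each of them, and we have (d).

In the second case $2(K_T+D)$ is Cartier over $P$ by (C), and $D$ is smooth or nodal there. The form $\rho^2$ has even order everywhere. So there is a rational function $u$ on $C$ such that $u\rho^2$ has leading term $(dw/w)^2$ at every point of $D^\nu$ over $P$, where $w$ is a local parameter. Then $u\rho^2$ generates $\cO_T(2(K_T+D))|_D$ over $P$, and it lifts to a generator of $\cO_T(2(K_T+D))$. By $(*)$, this lift generates $\omega_S^{[2]}$. So we have (a).
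\end{proof}

In the cases (b), (c) and (d), let $\pi:Y\to T$ be the minimal resolution of the points over $P$, and let $E=\sum E_i$ be the exceptional divisor. We write
\[
\pi^*(K_T+D)=K_Y+D_Y+B,\qquad B=\sum(1-\alpha_i)E_i,
\]
and set
\[
F_m=\lceil(m-1)B\rceil-(m-1)B,\qquad e(m)=\tfrac12F_m\cdot(F_m+K_Y).
\]

In the case (d), the fact (T) shows that $(T,D)$ is formally isomorphic, at each point over $P$, to the quotient of $(\mathbb A^2_{x,z},\{x=0\})$ by $\mu_r$ with weights $(a,1)$, where $(a,r)=1$. The different is $1-1/r$, so $r$ does not depend on the point. Looking at monomials, we get an exact sequence near such a point $P'$:
\[
0\to\cO_T(m(K_T+D)-D)\to\cO_T(m(K_T+D))\to\cO_D\bigl(mK_D+\lfloor m(1-\tfrac1r)\rfloor P'\bigr)\to0 .
\]
Let $n$ be the order of $\rho$ at $P'$. Put $\gamma=(n+1-1/r)/2$ in the case (d1), and $\gamma=n+1-1/r$ in the case (d2). By $(*)$, the curve $C$ is smooth at $P$, and near $P$ we have
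\begin{equation}\label{quot}
\omega_S^{[m]}\big/\nu_*\cO_T(m(K_T+D)-D)\simeq\cO_C(\lfloor m\gamma\rfloor P)\,\theta^m .
\end{equation}

\begin{DF}
Define a function $h$ as follows. In the case \textup{(b)}, $h=0$. In the case \textup{(c)}, $h(m)=1$ if $r_1,r_2,r_3$ all divide $m$, and $h(m)=0$ otherwise. In the case \textup{(d)}, $h(m)=\lfloor m\gamma\rfloor-m\gamma$. Then $c(m)-e(m)-h(m)$ is independent of $m$.
\end{DF}

\begin{proof}
Put $N_m=K_Y+(m-1)(K_Y+D_Y)$ and $G_m=N_m+\lceil(m-1)B\rceil$. Since $G_m\equiv K_Y+F_m$ over $T$, we have $R^1\pi_*\cO_Y(G_m)=0$ by (V). Moreover
\[
\pi_*\cO_Y(G_m)\subset\cO_T(m(K_T+D)-D).
\]
This is an equality in the cases (b) and (d), because $T$ is then klt and so $G_m\ge\lfloor\pi^*(m(K_T+D)-D)\rfloor$.

In the case (c), let $E_0$ be the central curve. Then $\lfloor B\rfloor=E_0$, and the same argument gives $\omega_S^{[m]}=\pi_*\cO_Y(G_m+E_0)$. The curves meeting $E_0$ have $\alpha=1/r_j$. Hence, with braces for fractional parts,
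\[
(G_m+E_0)\cdot E_0=-2+F_m\cdot E_0=-2+\sum_j\Bigl\{\frac{m-1}{r_j}\Bigr\}\le0 .
\]
Equality holds exactly when all the $r_j$ divide $m$. So $\pi_*\cO_Y(G_m)$ has colength $h(m)$ in $\omega_S^{[m]}$.

Now we compute $\chi(\cF_m)$ modulo polynomials in $m$. Let $J\subset\cO_{\bar S}$ be the ideal of the closure of $C$; it is the unit ideal in the normal cases, after shrinking $Z$. Let $\mathcal G_m\subset\cF_m$ be equal to $\nu_*\pi_*\cO_Y(G_m)$ near $P$ and to $J\otimes L^m$ elsewhere. By the preceding paragraph and \eqref{quot}, $\chi(\cF_m/\mathcal G_m)-h(m)$ is a polynomial.

Extend $Y\to S$ to a proper morphism $q:\bar Y\to\bar S$ with $q^{-1}(S)=Y$. Let $\mathcal N_m$ be equal to $\cO_Y(N_m)$ on $Y$ and to $J\cO_{\bar Y}\otimes q^*L^m$ outside $q^{-1}(P)$. It is the tensor product of a fixed sheaf with the $m$-th power of an invertible sheaf, so $\chi(\mathcal N_m)$ is a polynomial.

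The natural map $\mathcal G_m\to Rq_*\mathcal N_m(\lceil(m-1)B\rceil)$ is an isomorphism over $S$. Its cone is a fixed complex supported outside $S$, tensored with $L^m$, and so it too has polynomial Euler characteristic. Finally, Riemann--Roch on the exceptional curves gives
\begin{align*}
\chi\bigl(\mathcal N_m(\lceil(m-1)B\rceil)\bigr)-\chi(\mathcal N_m)
&=\tfrac12\bigl(F_m+(m-1)B\bigr)\cdot\bigl(F_m+K_Y-(m-1)B\bigr)\\
&=e(m)+\tfrac12(m-1)B\cdot K_Y-\tfrac12(m-1)^2B^2 .
\end{align*}
By Lemma 1.2, the function $c-e-h$ is a polynomial. It is bounded, hence constant.
\end{proof}

\section{Base change theorem}

In the cases (c) and (d), the function $e$ is a sum of contributions from chains $E_1,\dots,E_n$ in which $E_1$ meets a curve $D'$ of coefficient 1, namely $E_0$ or $D_Y$.

\begin{lemma}
Let $r\ge2$ be the determinant of such a chain, and $q$ that of $E_1,\dots,E_{n-1}$. Thus $0<q<r$, and $q=1$ exactly when $n=1$. The contribution $e'$ of the chain satisfies
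\[
e'(0)=-\frac12\Bigl(1-\frac1r\Bigr),\qquad e'(1)=0,\qquad e'(2)=\frac12\Bigl(1-\frac1r\Bigr)-\frac qr .
\]
If $n=1$, then $e'(m)=j(r-2-j)/2r$, where $0\le j<r$ and $j\equiv m-1 \pmod r$.
\end{lemma}

\begin{proof}
We restrict $E$, $B$ and $F_m$ to the chain. We have $\alpha_1=1/r$ and $\alpha_n=q/r$. Since $F_0=B$ and $B+K_Y\equiv-D'$, we get $e'(0)$. Also $F_1=0$.

Next, $F_2=\sum\alpha_iE_i\equiv K_Y+D'+E$ has degree $-1$ on $E_n$ and degree 0 on the other curves. Hence
\[
F_2^2=-\alpha_n,\qquad F_2\cdot K_Y=F_2\cdot(F_2-E-D')=-\alpha_n+1-\alpha_1 ,
\]
which gives $e'(2)$. If $n=1$, then $F_m=(j/r)E_1$, $E_1^2=-r$ and $K_Y\cdot E_1=r-2$.
\end{proof}

For coprime integers $a$ and $r$, we let $\mu_r$ act on the variables $(x,y,z)$ with weights $(a,-a,1)$. An action of $\mu_r$ is the same as a $\Z/r$-grading, so $r$ may be divisible by the characteristic.

\begin{BC}
Under Assumption 1.1, the sheaf $\omega_Z^{[m]}$ is Cohen--Macaulay and $\omega_Z^{[m]}|_S\simeq\omega_S^{[m]}$ for every $m\in\Z$. Moreover, in the cases \textup{(b)} and \textup{(d2)} the completion of $\cO_{S,P}$ is isomorphic to
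\[
\bigl(k[[x,y,z]]/(xy-z^{dr})\bigr)^{\mu_r}\quad\text{and}\quad\bigl(k[[x,y,z]]/(xy)\bigr)^{\mu_r},
\]
respectively, for suitable positive integers $a,d,r$.
\end{BC}

\begin{proof}
We show that $c=0$ in each case of Lemma 1.3. We shall compare $Z$ with the two models
\begin{equation}\label{models}
\Spec\bigl(A[x,y,z]/(xy-z^{dr}-t)\bigr)^{\mu_r},\qquad
\Spec\bigl(A[x,y,z]/(xy-t)\bigr)^{\mu_r}.
\end{equation}
In both, the action is free outside one closed point, and Assumption 1.1 holds. Their sheaves $\omega^{[m]}$ are graded pieces of a Cohen--Macaulay ring, so their defects vanish.

\emph{Case} (a). The sheaf $\cF_2$ is invertible and $\cF_{m+2}=\cF_m\otimes\cF_2$. By Lemma 1.2, $c$ is a polynomial on the even integers and also on the odd integers. Being bounded, it takes only the values $c(0)=c(1)=0$.

\emph{Case} (b). We have $c=e$, since both vanish at $m=1$. Here $0<\alpha_i<1$ for all $i$, so $F_2=\sum\alpha_iE_i\equiv K_Y+E$. If $v_i$ is the number of neighbors of $E_i$, then $F_2\cdot E_i=v_i-2$. The graph is a tree, so $F_2\cdot E=-2$. Therefore
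\[
c(2)=F_2^2+1=1-\sum_i(2-v_i)\alpha_i .
\]

Suppose that the graph is a fork with central curve $E_0$. The determinants $r_j$ of its three branches satisfy $\sum1/r_j>1$. The outer end of the $j$-th branch has $\alpha=(\alpha_0+q_j)/r_j$, where $q_j\ge1$ is the determinant of the rest of that branch. Thus
\[
c(2)=1+\alpha_0-\sum_j\frac{\alpha_0+q_j}{r_j}\le(1+\alpha_0)\Bigl(1-\sum_j\frac1{r_j}\Bigr)<0,
\]
which is impossible.

So the graph is a chain, and $S$ is toric of some type $\frac1n(1,q)$. Let $0<q'<n$ with $qq'\equiv1\pmod n$. The two ends have $\alpha=(1+q)/n$ and $(1+q')/n$. Since $c(2)$ is a nonnegative integer, $q+q'+2=n$. Multiplying by $q$, we see that $n$ divides $(q+1)^2$. Hence $n=dr^2$ and $q=drb-1$ with $(b,r)=1$.

This is the closed fiber of the first model in \eqref{models}, with $ab\equiv1\pmod r$. The function $e$ depends only on the graph. Theorem 1.4 applied to the model therefore gives $e=0$, and so $c=0$.

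\emph{Case} (c). We have $c=e+h$, since all three functions vanish at $m=1$. Lemma 2.1 and the equality $\sum1/r_j=1$ give
\[
0\le c(2)=\sum_j\frac{1-q_j}{r_j}.
\]
So each of the three chains is a single curve. By Lemma 2.1, the nonzero values of $e'$ are as follows, where $m$ is taken modulo $r$:
\[
\begin{array}{ll}
r=2:& e'(0)=-\frac14,\\[2pt]
r=3:& e'(0)=-\frac13,\\[2pt]
r=4:& e'(0)=-\frac38,\quad e'(2)=\frac18,\\[2pt]
r=6:& e'(0)=-\frac5{12},\quad e'(2)=e'(4)=\frac14,\quad e'(3)=\frac13 .
\end{array}
\]
Adding them for each of the three triples, we find $e+h=0$.

\emph{Case} (d1). If $r\ge2$, then $h(2)=-(1-1/r)$, and
\[
c(2)=e'(2)-e'(0)+h(2)=-q/r<0 .
\]
Hence $r=1$. Then $e=0$ and $0\le c=h\le0$.

\emph{Case} (d2). If $r=1$, then $S$ has normal crossings at $P$ by $(*)$. Let $r\ge2$, and let $q_1,q_2$ belong to the two chains. Then $h(2)=-(1-2/r)$, and
\[
c(2)=2\Bigl(1-\frac1r\Bigr)-\frac{q_1+q_2}r-\Bigl(1-\frac2r\Bigr)=1-\frac{q_1+q_2}r .
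\]
So $q_1+q_2=r$. This means that the two branches of $S$ have weights $(a,1)$ and $(-a,1)$. Thus $e$ and $h$ are the same as for the second model in \eqref{models}, and $c=0$.

It remains to identify $S$ in this case. By $(*)$ it is obtained by gluing the two branches along $D$. For any unit $u(z^r)$, the ring $k[[x,z]]^{\mu_r}$ has an automorphism which preserves $D$ and sends $z^r$ to $uz^r$. Namely, take an integral linear form $\ell$ on the lattice of invariant exponents with $\ell(0,r)=1$, and multiply $x^iz^j$ by $u^{\ell(i,j)}$. So we may assume that the gluing identifies the two coordinates $z^r$. Then $S$ has the stated form.
\end{proof}

\section{Classification of singularities}

\begin{assumption}
Let $X$ be a normal integral scheme, flat and quasi-projective over $A$ of relative dimension 2, with $K_X$ $\Q$-Cartier. We assume that
\begin{enumerate}
\item the generic fiber is smooth,
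\item the closed fiber $X_s$ is reduced and satisfies $(S_2)$,
\item its irreducible components $S_i$ are normal and $\Q$-Cartier,
\item outside a finite set $\Sigma$, the scheme $X$ is regular and $X_s$ has normal crossings,
\item every divisor over $X$ with center in $\Sigma$ has discrepancy greater than $-1$ for $(X,X_s)$.
\end{enumerate}
\end{assumption}

These are the conditions (1)--(5) of [K1, 1.1]. The condition (6) there is the first assertion of the next theorem, and the normal forms are those of [K1, Theorems 4.1 and 4.4]. We put $D_i=\sum_{j\ne i}S_j|_{S_i}$.

\begin{theorem}
Under Assumption 3.1, all the sheaves $\omega_X^{[m]}$ are Cohen--Macaulay. At each closed point $P\in X_s$, one of the following holds.
\begin{enumerate}
\item $\hat\cO_{X,P}\simeq A[[x,y,z]]/(xyz-t)$.
\item $\hat\cO_{X,P}\simeq(A[[x,y,z]]/(xy-t))^{\mu_r}$ with $r\ge1$.
\item $\hat\cO_{X,P}\simeq(A[[x,y,z]]/(xy-G(z^r)))^{\mu_r}$ with $r\ge2$ and $G(w)\equiv w^d\pmod t$ for some $d\ge1$.
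\item $X_s$ is smooth or has a rational double point at $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
By adjunction, the pairs $(S_i,D_i)$ are dlt, and they are plt at the points of $\Sigma$. So Assumption 1.1 holds, and the first assertion follows from Theorem 2.2.

We may assume that $P\in\Sigma$ and that (4) does not hold. Since $D_i$ is smooth at $P$, at most two components pass through $P$. So we are in the case (b) or (d2). Thus $\hat\cO_{X_s,P}=R_0^{\mu_r}$, where $R_0$ is one of the two hypersurface rings in Theorem 2.2. The canonical module of $R_0$ has a generator $\sigma$ of weight 1, and the part of $R_0$ of weight $m$ is the completion of $\omega_{X_s}^{[-m]}$.

By Theorem 2.2, $\sigma^r$ lifts to a generator of $\hat\omega_X^{[r]}$. This generator makes $R=\bigoplus_{m=0}^{r-1}\hat\omega_X^{[-m]}$ a $\Z/r$-graded algebra, flat over $A$, with $R^{\mu_r}=\hat\cO_{X,P}$. By Theorem 2.2 again, $R/tR=R_0$. Lifting $x,y,z$ to homogeneous elements, we get $R=A[[x,y,z]]/(\Phi)$, where $\Phi$ has weight 0 and lifts the equation of $R_0$.

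Write $\Phi=xy+xf+yg-G(z^r)$ with $f,g$ homogeneous and divisible by $t^n$, $n\ge1$. The substitution $x\mapsto x-g$, $y\mapsto y-f$ gives an expression of the same kind with $2n$ in place of $n$. In the limit $\Phi=xy-G(z^r)$. In the case (b) this proves (3).

In the case (d2) we have $G=tG_1$. Where $z\neq0$, the invariant equation is $(xz^{-a})(yz^a)=tG_1(z^r)$. Since $X$ is regular at the generic point of the double curve, $t$ does not divide $G_1$.

Suppose that $G_1$ is not a unit. Then the 2-dimensional set $\{y=G_1=0\}\subset\Spec R$ meets $\{x=t=0\}$ only in the closed point. But the latter set is the zero set of one function by (3) of Assumption 3.1, so this contradicts Krull's theorem. Hence $G_1$ is a unit. Absorbing it into $x$, we obtain (2).
\end{proof}

A flat scheme of relative dimension 2 over a discrete valuation ring $A$ is called \emph{semistable} if its generic fiber is smooth and geometrically connected, and it is Zariski locally \'etale over $\Spec A[x_0,x_1,x_2]/(x_0\cdots x_j-t)$ for some $j\le2$.

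By [TY, Theorem 1.1], one can run a $K$-minimal model program from a projective semistable scheme. It ends with a minimal model or a Mori fiber space, whose total space is Cohen--Macaulay and has normal fiber components. This output $X$ is $\Q$-factorial and terminal, its generic fiber is smooth, and $(X,X_s)$ is dlt. So it satisfies Assumption 3.1, and we obtain the following.

\begin{corollary}
In every residue characteristic, a projective semistable scheme over $A$ has a minimal model or a Mori fiber space model which satisfies all six conditions of \textup{[K1, 1.1]} and has only the singularities of Theorem 3.2.
\end{corollary}

\section{Vanishing theorem}

\begin{definition}
A flat projective $A$-scheme $X$ is called \emph{standard} if its generic fiber is a smooth geometrically connected surface, the components $S_i$ of $X_s$ are normal, and every closed point is of one of the four types in Theorem 3.2. Then $X$ is normal, $K_X$ and the $S_i$ are $\Q$-Cartier, the pairs $(S_i,D_i)$ are dlt, and $K_X|_{S_i}=K_{S_i}+D_i$. The irreducible components of the $D_i$ are called \emph{double curves}.

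A $\Q$-divisor $V=-\sum a_iS_i$ with pairwise distinct $a_i$ is called \emph{convex} if
\[
V+mK_X\sim_\Q H+G
\]
for an integer $m$, an ample $\Q$-divisor $H$, and an effective $\Q$-divisor $G$ which contains no $S_i$ and no double curve.
\end{definition}

\begin{lemma}
Let $X$ be standard with generic fiber of general type. Then there are an extension $A'=A[s]/(s^N-t)$, a standard $A'$-scheme $X'$ and a birational morphism $\mu:X'\to X\otimes_AA'$ such that $K_{X'}=\mu^*K_X$ and $X'$ has a convex divisor.
\end{lemma}

\begin{proof}
Take an ample Cartier divisor $H_0$ on $X$. Since $K_X$ is big on the generic fiber, there is an effective Cartier divisor $G_0\sim mK_X-H_0$ for some $m>0$.

Let $\xi$ be a triple point or the generic point of a double curve. The ring $\cO_{X,\xi}$ is regular, and the equations of the $S_i$ through $\xi$ form a regular system of parameters $x=(x_i)$. A local equation of $G_0$ is a finite sum $\sum u_\beta x^\beta$ with unit coefficients $u_\beta$, where the $x^\beta$ are the minimal generators of the smallest monomial ideal containing that equation.

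On the simplex $\{w_i\ge0,\ \sum w_i=1\}$ of $\xi$, put $\varphi(w)=\min_\beta\langle w,\beta\rangle$. This is the order of $G_0$ along the monomial valuation with weights $w$. So $\varphi$ is a well-defined piecewise affine function on the dual complex of $X_s$, and its domains of linearity form a projective rational subdivision. By [KKMS, Chapter III, Theorem 4.1], for a suitable $N$ this subdivision has a projective refinement into simplices which are unimodular for the lattice of points with coordinates in $\frac1N\Z$.

Let $X^\circ\subset X$ be the open subset where $X$ is regular and $X_s$ has normal crossings. Its complement is finite. The triangulation defines a projective toroidal modification $\mu$ of $X^\circ\otimes A'$ (cf.\ [KKMS, Chapter IV, \S3]). The new scheme is regular, its closed fiber is a reduced simple normal crossing divisor, and $\mu$ is crepant. There is a $\mu$-ample divisor $V_1\le0$ supported on the closed fiber.

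We extend the ideals $\mu_*\cO(nV_1)$ to $X\otimes A'$ by direct image, and let $X'$ be the $\Proj$ of their sum. We examine this at the omitted points. At points of type (3) or (4) of Theorem 3.2 nothing is modified, and these types are preserved by the base change.

At a point of type (2), the completed ideals are the $\mu_r$-invariant parts of ideals generated by monomials in $x,y,s$ in the ring $A'[[x,y,z]]/(xy-s^N)$. So their sum is finitely generated, and $X'$ is the quotient by $\mu_r$ of the usual crepant resolution of $xy=s^N$. That resolution has charts
\[
uv=s,\qquad u=x/s^j,\quad v=y/s^{N-1-j}\qquad(0\le j<N),
\]
on which $\mu_r$ acts on $(u,v,z)$ with weights $(a,-a,1)$. The action is free outside the origins of the charts, and these give points of type (2). Hence $X'$ is standard, $\mu$ is crepant, and $V_1$ is $\mu$-ample on all of $X'$.

Write $\mu^*G_0=G_v+G$, where $G_v$ is supported on the closed fiber and $G$ contains none of its components. Let $\xi'$ be a point of $X'$ which corresponds to a simplex of the triangulation of full dimension inside the simplex of $\xi$. On the interior of the small simplex, the minimum defining $\varphi$ is attained by a single exponent $\beta_0$. The other monomials $x^{\beta-\beta_0}$ then vanish at $\xi'$. Hence the equation of $G_0$ is $x^{\beta_0}$ times a unit at $\xi'$, and $\xi'\notin G$.

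Every double curve of $X'$ contains such a point $\xi'$. Indeed, it either dominates a double curve of $X$, or lies over a triple point of $X$ and contains a triple point of $X'$. Thus $G$ contains no double curve.

For small rational $\epsilon>0$ the divisor $H=\mu^*H_0+\epsilon V_1$ is ample, and $V=\epsilon V_1-G_v$ satisfies $V+mK_{X'}\sim_\Q H+G$. Since ampleness is an open condition, we may perturb $V$ and $H$ together so that the coefficients of $V$ are distinct.
\end{proof}

\begin{lemma}
Let $(E,\Gamma)$ be a projective dlt surface over $k$ with $\Gamma$ reduced and $K_E+\Gamma\equiv0$. Suppose that $\Gamma=\Gamma^++\Gamma^-$, where $\Gamma^-$ is the support of an effective nef and big $\Q$-divisor $M$. Then
\[
H^i(E,\cO_E(-\Gamma^+))=H^i(E,\cO_E(K_E+\Gamma^-))=0\qquad\text{for } i>0 .
\]
\end{lemma}

\begin{proof}
For small $\epsilon>0$ the pair $(E,\Gamma^--\epsilon M)$ is klt, and
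\begin{equation}\label{kv}
-\Gamma^+\equiv K_E+\Gamma^-=K_E+(\Gamma^--\epsilon M)+\epsilon M .
\end{equation}
The curve $\Gamma^-$ is nonempty, and it is connected by the Hodge index theorem. Both groups $H^2$ vanish by Serre duality, since $K_E+\Gamma^+\equiv-\Gamma^-$.

The group $H^1(\cO_E(K_E+\Gamma^-))$ is dual to $H^1(\cO_E(-\Gamma^-))$. So the lemma holds whenever $H^1(\cO_E)=0$ and $\Gamma^+$ is connected or empty.

If $\Gamma^+=0$, then $-(K_E+\Gamma^--\epsilon M)$ is nef and big. After a small change of the boundary it becomes ample. Then $H^1(\cO_E)=0$ by (M), and we are done.

If $\Gamma^+\ne0$, we run the minimal model program for $K_E+\Gamma^-\equiv-\Gamma^+$. It gives a birational morphism $g:E\to E'$ to a klt surface with a Mori fiber space structure for which $g_*\Gamma^+$ is relatively ample.

Suppose that the base of this fiber space is a curve, and let $h$ be the morphism from $E$ to it. Both of our divisors have negative degree on a general fiber, so their direct images by $h$ are zero. Their higher direct images are zero by \eqref{kv} and (V). So all their cohomology groups vanish.

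Otherwise $E'$ has Picard number 1, and $-K_{E'}\equiv g_*\Gamma$ is ample. Since klt surface singularities are rational, (M) gives $H^1(\cO_E)=H^1(\cO_{E'})=0$. We have $g^*g_*\Gamma^+\ge\Gamma^+$, because each step of the program is positive for $\Gamma^+$. So $g(\Gamma^+)$ is the support of $g_*\Gamma^+$, which is connected.

By \eqref{kv} and (V), we have $R^1g_*\cO_E(-\Gamma^+)=0$. Hence $\cO_{E'}\to g_*\cO_{\Gamma^+}$ is surjective, and $\Gamma^+\to g(\Gamma^+)$ has connected fibers. Therefore $\Gamma^+$ is connected.
\end{proof}

\begin{VT}
Let $X$ be a standard $A$-scheme which has a convex divisor. Let $\psi:X_s\to Y$ be a morphism to a projective $k$-scheme such that $K_X$ has degree 0 on every curve contracted by $\psi$. Then
\[
R^i\psi_*\cO_{X_s}=R^i\psi_*\omega_{X_s}=0\qquad\text{for } i>0 .
\]
If moreover $\psi_*\cO_{X_s}=\cO_Y$, then $Y$ is Cohen--Macaulay.
\end{VT}

\begin{proof}
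Let $V=-\sum a_iS_i$ be convex. We split the double curves on $S_i$ into
\[
\Gamma_i^+=\sum_{a_j>a_i}S_j|_{S_i},\qquad\Gamma_i^-=\sum_{a_j<a_i}S_j|_{S_i}.
\]
By the local forms (1) and (2) of Theorem 3.2, the scheme theoretic intersection of $S_i$ with any union of other components is a reduced curve or is empty. Therefore, if we build up $X_s$ by adding the components in decreasing order of the $a_i$, we obtain a filtration of $\cO_{X_s}$ with graded pieces $\cO_{S_i}(-\Gamma_i^+)$.

The opposite order gives a filtration with graded pieces $\cO_{S_i}(-\Gamma_i^-)$. These are Cohen--Macaulay sheaves of dimension 2. Dualizing, we obtain a filtration of $\omega_{X_s}$ with graded pieces $\cO_{S_i}(K_{S_i}+\Gamma_i^-)$. It is enough to prove that all these pieces have no higher direct images.

Since $X_s\sim0$, we have
\[
V|_{S_i}\sim_\Q\sum_{j\ne i}(a_i-a_j)S_j|_{S_i}=M_i-M_i',
\]
where $M_i$ and $M_i'$ are effective with supports $\Gamma_i^-$ and $\Gamma_i^+$, respectively. In the notation of Definition 4.1,
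\[
M_i\equiv H|_{S_i}+G|_{S_i}+M_i'\qquad\text{over } Y .
\]
So $M_i$ is big over $Y$. The effective divisor $G|_{S_i}+M_i'$ has no component in common with $M_i$. Hence $M_i$ is positive on those of its own components which are contracted by $\psi$, and it is nef over $Y$.

We also have $K_{S_i}+\Gamma_i^++\Gamma_i^-\equiv0$ over $Y$. If $\psi(S_i)$ is a point, the required vanishing is Lemma 4.3. Otherwise the relation \eqref{kv} holds over $Y$, and the vanishing follows from (V).

If $\psi_*\cO_{X_s}=\cO_Y$, then $R\psi_*\cO_{X_s}=\cO_Y$. By Grothendieck duality, the dualizing complex of $Y$ is $R\psi_*\omega_{X_s}[2]=\psi_*\omega_{X_s}[2]$. It is concentrated in one degree, so $Y$ is Cohen--Macaulay.
\end{proof}

\section{Stable limit theorem}

\begin{SL}
Let $A$ be an excellent discrete valuation ring of arbitrary residue characteristic. Let $X^{(0)}$ be a projective semistable scheme of relative dimension 2 over $A$ whose generic fiber is of general type. Then the ring
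\[
R=\bigoplus_{m\ge0}H^0(X^{(0)},mK_{X^{(0)}})
\]
is finitely generated over $A$, and $Z=\Proj R$ is a stable family. More precisely,
\begin{enumerate}
\item $Z$ is normal, Cohen--Macaulay and flat over $A$, and $K_Z$ is an ample $\Q$-Cartier divisor,
\item the geometric closed fiber of $Z$ is semi log canonical,
\item for every $m\in\Z$, the sheaf $\omega_Z^{[m]}$ is Cohen--Macaulay, and its restriction to the closed fiber $Z_s$ is $\omega_{Z_s}^{[m]}$.
\end{enumerate}
\end{SL}

\begin{proof}
We may pass to a complete extension of $A$ with the same uniformizer and algebraically closed residue field. Indeed, semistability is preserved, the formation of $R$ commutes with this extension, and the assertions descend by faithful flatness.

By Corollary 3.3 there is a minimal model $X$ of $X^{(0)}$ which is standard. It has the same canonical ring $R$. Let $X'$ be given by Lemma 4.2, and let $m_0K_X$ be Cartier. For every multiple $m$ of $m_0$ we have
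\[
H^0(X',mK_{X'})=R_m\otimes_AA'.
\]

The surface $X'_s$ is semi log canonical and its canonical divisor is nef. By the abundance theorem for such surfaces ([T1], and [FA, Chapter 12] in characteristic 0), this divisor is semiample. Let $\psi:X'_s\to Y$ be the associated morphism with $\psi_*\cO_{X'_s}=\cO_Y$. After replacing $m_0$ by a multiple, $m_0K_{X'_s}$ is the pull-back of an ample invertible sheaf $L$ on $Y$.

By Theorem 4.4, $Y$ is Cohen--Macaulay, and
\[
H^1(X'_s,nm_0K_{X'_s})=H^1(Y,L^n)=0\qquad\text{for } n\gg0 .
\]
For such $n$, all sections of $nm_0K_{X'_s}$ lift to $X'$, and $R_{nm_0}\otimes_Ak=H^0(Y,L^n)$. It follows that $K_{X'}$ is semiample, and hence so is $K_X$. Thus $R$ is finitely generated, and the closed fiber of $Z$ is $Y$. In particular $Z_s$ is reduced and Cohen--Macaulay.

The scheme $Z$ is normal and flat over $A$. The morphism $X\to Z$ is birational and crepant, so $K_Z$ is ample and $(Z,Z_s)$ is log canonical. By [Ko1, Theorem 2.31], $Z_s$ has at most nodes in codimension 1. By adjunction, its normalization together with the conductor is log canonical. So $Z_s$ is semi log canonical.

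The generic fiber of $Z$ is the canonical model of a smooth surface. It has geometrically only rational double points, and so it is Gorenstein. This proves (1) and (2), and shows that $Z$ satisfies Assumption 1.1. Now (3) follows from Theorem 2.2.
\end{proof}

Thus a smooth projective surface of general type over the fraction field of $A$ has stable reduction as soon as it has a projective semistable model, with no exception at the primes 2, 3 and 5. Flatness and Serre vanishing also give the following.

\begin{corollary}
In the situation of Theorem 5.1, let $W$ be the minimal model of the geometric generic fiber. Then
\[
\chi\bigl(Z_s,\omega_{Z_s}^{[m]}\bigr)=\chi(\cO_W)+\tfrac12m(m-1)K_W^2\qquad\text{for all } m\in\Z ,
\]
and $h^0(Z_s,\omega_{Z_s}^{[m]})$ is the $m$-th plurigenus of $W$ for all sufficiently large $m$.
\end{corollary}

\end{document}
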